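\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{a4wide}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\LO}{LO}
\newcommand{\IR}{\mathbb R}
\newcommand{\cc}{\mathfrak c}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[The space $c_0$ as a Lipschitz factor of spaces $C(K)$]{On the space $c_0$ as a Lipschitz factor of $\ell_\infty$ and of other spaces $C(K)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Cembranos and Freniche, $c_0$ is complemented in $C(K\times L)$ whenever the compact spaces $K$ and $L$ are infinite. For a single compact space this fails, as $\ell_\infty=C(\beta\omega)$ shows. We prove that no product is needed once linear isomorphisms are replaced by bi-Lipschitz bijections: for every infinite compact space $K$, the Banach space $C(K)$ is Lipschitz isomorphic to $C(K)\oplus c_0$. The same holds for every Banach space containing $C[0,1]$.

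In particular, $\ell_\infty$ is Lipschitz isomorphic to $\ell_\infty\oplus c_0$. Thus $\ell_\infty$ is not determined by its Lipschitz structure, and neither the Grothendieck property nor injectivity is a Lipschitz invariant. In fact, the Banach spaces Lipschitz isomorphic to $\ell_\infty$ fall into exactly $2^{\cc}$ isomorphism classes.

As a corollary, every infinite-dimensional space $C(K)$ is Lipschitz isomorphic to its hyperplanes and has $c_0$ as a Lipschitz quotient.
\end{abstract}

\maketitle

\section{Introduction}

A Banach space $E$ has the \textit{Grothendieck property} if weak$^*$ and weak convergence of sequences coincide in $E^*$. The model example is $\ell_\infty=C(\beta\omega)$, see \cite{Gr}. The property passes to quotients and fails for $c_0$, so a space with this property has no complemented copy of $c_0$. For spaces $C(K)$ this is the only obstruction \cite{Ce}. Our starting point is the fact that the obstruction is always present in products.

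\begin{theorem}[\cite{Ce}, \cite{Fr}]\label{CF}
If $K$ and $L$ are infinite compact spaces, then $c_0$ embeds in $C(K\times L)$ as a complemented subspace. Equivalently, $C(K\times L)$ is isomorphic to $C(K\times L)\oplus c_0$.
\end{theorem}

K\k{a}kol, Marciszewski, Sobota and Zdomskyy \cite{KMSZ} extended this theorem to pseudocompact products and to the pointwise topology. They deduced that, for infinite Tychonoff spaces $X$ and $Y$, the space $C_p(X\times Y)$ is isomorphic to its product with the real line, and that it has $\IR^\omega$ or $c_0$, with the product topology, as a quotient. For a single compact space the corresponding linear statements are false. The space $\ell_\infty$ has no quotient isomorphic to $c_0$. The spaces $C(K)$ with few operators, constructed by Koszmider \cite{Ko} and Plebanek \cite{Pl}, are not isomorphic to their hyperplanes, and some of them are indecomposable.

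In this paper we ask whether these phenomena can be detected by the metric of $C(K)$. Two Banach spaces $E$ and $F$ are \textit{Lipschitz isomorphic}, in symbols $E\sim F$, if there is a bijection between them which is Lipschitz together with its inverse. Several classical spaces are determined up to linear isomorphism by this relation: $\ell_p$ and $L_p$ for $1<p<\infty$ (Heinrich and Mankiewicz \cite{HM}), and $c_0$ (Godefroy, Kalton and Lancien \cite{GKL}). The first Lipschitz isomorphic spaces which are not isomorphic were found by Aharoni and Lindenstrauss \cite{AL}, and their example was generalized as follows.

\begin{theorem}[\cite{AL}, \cite{DGZ}]\label{DGZ}
If some finite Cantor--Bendixson derivative of a compact space $K$ is empty, then $C(K)\sim c_0(\Gamma)$ for some set $\Gamma$.
\end{theorem}

Separable examples were announced very recently in \cite{OA1}. The preprint \cite{OA2} announces a specially constructed separable space $E$ which does not contain $c_0$ and satisfies $E\sim E\oplus c_0$. We do not use these two results. For background we refer to \cite{BL}.

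To the best of our knowledge, the case of $\ell_\infty$ has remained open.

\begin{problem}\label{problem}
Is every Banach space Lipschitz isomorphic to $\ell_\infty$ linearly isomorphic to $\ell_\infty$? In particular, is $\ell_\infty\oplus c_0$ Lipschitz isomorphic to $\ell_\infty$?
\end{problem}

Lindenstrauss \cite{Li} showed that $c_0$ is a Lipschitz retract of $\ell_\infty$. However, the method of \cite{AL} produces a product decomposition from a Lipschitz right inverse of a quotient map, and Kalton \cite{Ka} proved that the quotient map $\ell_\infty\to\ell_\infty/c_0$ has no such inverse. Our main result shows that $c_0$ splits off nevertheless.

\begin{theorem}\label{main}
Let $E$ be a Banach space.
\begin{enumerate}
\item If $E$ contains an isomorphic copy of $C[0,1]$, then $E\sim E\oplus c_0$.
\item If $E$ contains an isomorphic copy of $\ell_\infty$, then $E\sim E\oplus c_0(\cc,\ell_\infty)$.
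\end{enumerate}
\end{theorem}

Both parts apply, for instance, to $\ell_\infty/c_0$, to $H^\infty$ and to all infinite-dimensional von Neumann algebras, regarded as real spaces. Theorem \ref{main} settles Problem \ref{problem} in a strong form.

\begin{theorem}\label{linfty}
The following statements hold.
\begin{enumerate}
\item Each of the spaces
$$\ell_\infty\oplus c_0,\qquad \ell_\infty\oplus c_0(\cc),\qquad c_0(\ell_\infty),\qquad \ell_\infty(c_0),\qquad c_0(\cc,\ell_\infty)$$
is Lipschitz isomorphic to $\ell_\infty$.
\item Up to linear isomorphism there are exactly $2^{\cc}$ Banach spaces Lipschitz isomorphic to $\ell_\infty$. Among them are $2^{\cc}$ pairwise non-isomorphic spaces $C(K)$.
\end{enumerate}
\end{theorem}

Already the space $\ell_\infty\oplus c_0$ shows that Lipschitz isomorphisms do not preserve the Grothendieck property, injectivity, or being isomorphic to a dual space. Moreover, $c_0(\ell_\infty)$ is isomorphic to $C(\beta\omega\times(\omega+1))$. So the Grothendieck space $C(\beta\omega)$ is Lipschitz isomorphic to one of the spaces covered by Theorem \ref{CF}.

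The second application removes the product from Theorem \ref{CF} and from its consequences. A Lipschitz map $Q\colon E\to F$ is a \textit{Lipschitz quotient map} \cite{BJLPS} if, for some $c>0$, the image of every ball $B(f,r)$ contains the ball $B(Q(f),cr)$.

\begin{corollary}\label{CK}
Let $K$ be an infinite compact space. Then:
\begin{enumerate}
\item $C(K)\sim C(K)\oplus c_0$;
\item $C(K)$ is Lipschitz isomorphic to each of its closed subspaces of finite codimension;
\item there is a Lipschitz quotient map from $C(K)$ onto $c_0$.
\end{enumerate}
\end{corollary}

In particular, the spaces from \cite{Ko} and \cite{Pl} are Lipschitz isomorphic to their hyperplanes and to decomposable spaces. Part (3) should be compared with \cite{JLPS}, where every \emph{separable} space containing $\ell_1$ is shown to have all separable Banach spaces as Lipschitz quotients.

For separable $E$, Sobczyk's theorem gives the conclusion of Theorem \ref{main}.(1) as soon as $E$ contains $c_0$. We cannot answer the following questions.

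\begin{problem}
Does $E\sim E\oplus c_0$ hold for every Banach space $E$ containing $c_0$?
\end{problem}

\begin{problem}
Is $\ell_\infty$ Lipschitz isomorphic to $\ell_\infty\oplus C[0,1]$, or to $C(\beta\omega\times\beta\omega)$?
\end{problem}

Let us describe the proof of Theorem \ref{main}.(1). Complemented copies of $c_0$ are obtained in \cite{KMSZ} from Josefson--Nissenzweig sequences of measures. In Section \ref{sec_JN} we build a nonlinear substitute for such a sequence. It is a Lipschitz map $E\to c_0$ which commutes with translations by a subspace $Y$, through a linear operator $T$ defined on $Y$. We can invert $T$ in a Lipschitz way only on one scale at a time. We therefore use countably many copies of the construction, one for each scale $2^{-k}$. In Section \ref{sec_twist} we find a Lipschitz isomorphism $\ell_\infty(c_0)\oplus c_0\to\ell_\infty(c_0)$ which changes the $k$th coordinate only on the scale $2^{-k}$. It is lifted to $E$ in Section \ref{sec_proof}.

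Some ingredients are classical. The use of truncations is in the spirit of \cite{Li}, and the final lifting is modelled on \cite{AL}. Passing between different linear maps as the scale varies goes back to Ribe \cite{Ri}. Lemma \ref{endowment} is a variant of Dow's endowment lemma for Cohen forcing, see \cite{DTW}.

\medskip

\noindent\textbf{Notation and terminology.}
Banach spaces are real and compact spaces are Hausdorff. We write $E\cong F$ for linear isomorphism and $\cc$ for the continuum. The sum $E\oplus F$ carries the maximum norm. The symbols $\ell_\infty(F)$ and $c_0(F)$ denote the spaces of bounded sequences and of null sequences in $F$. The space $c_0(\Gamma,F)$ is the $c_0$-sum of copies of $F$ indexed by $\Gamma$. For $r\ge0$ and $s\in\IR$ we put $\tau_r(s)=\max(-r,\min(s,r))$. Note that
\begin{equation}\label{trunc}
|\tau_r(s)-\tau_{r'}(s')|\le\max(|s-s'|,|r-r'|).
\end{equation}

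\section{A nonlinear Josefson--Nissenzweig property}\label{sec_JN}

In this section and the next we fix an infinite set $\Gamma$ and a non-empty, at most countable set $\Lambda$. We put
$$I=\Gamma\times\Lambda,\qquad Z=c_0(\Gamma,\ell_\infty(\Lambda)).$$
A subset of $I$ is \textit{small} if it is contained in $B\times\Lambda$ for some finite $B\subset\Gamma$. Thus $Z$ consists of those $z\in\ell_\infty(I)$ for which the set $\{i:|z(i)|>\eps\}$ is small for every $\eps>0$. A reader interested only in Theorem \ref{main}.(1) may take $\Gamma=\omega$ and $|\Lambda|=1$, so that $Z=c_0$.

Give $A=\Lambda\times\{-1,1\}$ the discrete topology. Let $\LO(\Gamma)\subset 2^{\Gamma\times\Gamma}$ be the compact space of all linear orders on $\Gamma$, and put
$$\Delta=\LO(\Gamma)\times(\beta A)^\Gamma.$$

A \textit{condition} $p$ consists of a finite set $\dom p\subset\Gamma$, a linear order on $\dom p$ and a function $\dom p\to A$. By $[p]$ we denote the set of all points $(\prec,a)\in\Delta$ whose restriction to $\dom p$ is $p$. The sets $[p]$ are non-empty and clopen, and every non-empty open subset of $\Delta$ contains one of them.

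Conditions $p$ and $q$ are \textit{compatible} if they have the same restriction to $\dom p\cap\dom q$. This is clearly so when $[p]\cap[q]\ne\emptyset$. Conversely, two linear orders which agree on the intersection of their domains have a common linear extension. So for compatible $p$ and $q$ there is a condition $r$ with $\dom r=\dom p\cup\dom q$ and $[r]\subset[p]\cap[q]$.

Write $A$ as the union of a non-decreasing sequence of finite sets $A_n$, $n\in\omega$. Let $\mathcal P_n$ be the set of all conditions $p$ with $|\dom p|\le n$ and with values in $A_n$.

\begin{lemma}\label{endowment}
Let $\mathcal F$ be a set of conditions such that every condition is compatible with some element of $\mathcal F$. Then for every $n\in\omega$ there is a finite set $\mathcal Q\subset\mathcal F$ such that every $p\in\mathcal P_n$ is compatible with some element of $\mathcal Q$.
\end{lemma}
\begin{proof}
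We define finite sets $\emptyset=B_0\subset B_1\subset\dots\subset B_{n+1}\subset\Gamma$. Given $B_j$, there are only finitely many $r\in\mathcal P_n$ with $\dom r\subset B_j$. For each of them choose $q_{j,r}\in\mathcal F$ compatible with $r$, and let $B_{j+1}$ be the union of $B_j$ and all the sets $\dom q_{j,r}$. Let $\mathcal Q$ consist of all conditions chosen for $j\le n$.

If $p\in\mathcal P_n$, then $\dom p$ misses $B_{j+1}\setminus B_j$ for some $j\le n$. Let $r$ be the restriction of $p$ to $\dom p\cap B_j$. Then $\dom p\cap\dom q_{j,r}\subset\dom r$, so $p$ is compatible with $q_{j,r}$.
\end{proof}

Let $i=(\alpha,\lambda)\in I$. Points $x=(\prec,a)$ and $x'=(\prec,a')$ of $\Delta$ form an \textit{$i$-pair} $(x,x')$ if $\alpha$ is the greatest element of $(\Gamma,\prec)$, the functions $a$ and $a'$ agree on $\Gamma\setminus\{\alpha\}$, and
$$a(\alpha)=(\lambda,1),\qquad a'(\alpha)=(\lambda,-1).$$
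We shall use the following obvious fact:
\begin{equation}\label{pairs}
\text{if $\alpha\notin\dom p$, then $[p]$ contains both points of some $(\alpha,\lambda)$-pair.}
\end{equation}

Let $Y$ be the set of those $g\in C(\Delta)$ for which, for each $i\in I$, the number
$$(Tg)(i)=\tfrac12\big(g(x)-g(x')\big)$$
does not depend on the choice of the $i$-pair $(x,x')$. Then $Y$ is a closed subspace of $C(\Delta)$ and $T\colon Y\to\ell_\infty(I)$ is a bounded linear operator. For $g=(g_k)_{k\in\omega}\in c_0(Y)$ we write $\mathbf Tg=(Tg_k)_{k\in\omega}$.

\begin{proposition}\label{reading}
Let $E$ be a Banach space containing $c_0(C(\Delta))$ isometrically as a subspace. Then there is a $1$-Lipschitz map $\Phi\colon E\to\ell_\infty(Z)$ such that
$$\Phi(f+g)=\Phi(f)+\mathbf Tg\qquad\text{for all $f\in E$ and $g\in c_0(Y)$.}$$
\end{proposition}
\begin{proof}
Fix $k\in\omega$. It is enough to find a $1$-Lipschitz map $\varphi\colon E\to Z$ such that $\varphi(0)=0$ and $\varphi(f+g)=\varphi(f)+Tg_k$ for $f\in E$ and $g\in c_0(Y)$. This map will be the $k$th coordinate of $\Phi$.

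\smallskip
\noindent{\bf Step 1. A choice of functionals.}
Give the dual ball $B_{E^*}$ the weak$^*$ topology. The set
$$\big\{(x,\nu)\in\Delta\times B_{E^*}:\ \nu(g)=g_k(x)\text{ for all }g\in c_0(C(\Delta))\big\}$$
is compact, and by the Hahn--Banach theorem it projects onto $\Delta$. By Zorn's lemma it has a minimal closed subset $M$ which still projects onto $\Delta$. For each $x\in\Delta$ choose $\nu_x$ with $(x,\nu_x)\in M$.

Given $f\in E$ and $\eps>0$, call a condition $q$ \textit{$(f,\eps)$-flat} if $|\nu_x(f)-\nu_{x'}(f)|\le2\eps$ for all $x,x'\in[q]$. We claim that every condition $p$ is compatible with an $(f,\eps)$-flat one. Indeed, pick $x_0\in[p]$ and put
$$O=\big\{(x,\nu)\in M:\ x\in[p],\ |\nu(f)-\nu_{x_0}(f)|<\eps\big\}.$$
This is a non-empty open subset of $M$. By minimality, the projection of $M\setminus O$ is a proper closed subset of $\Delta$, so it misses some set $[q]$. Then $(x,\nu_x)\in O$ for every $x\in[q]$. Hence $[q]\subset[p]$ and $q$ is $(f,\eps)$-flat.

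\smallskip
\noindent{\bf Step 2. The definition of $\varphi$.}
Let $i=(\alpha,\lambda)\in I$ and $f\in E$. For a condition $p$ with $\alpha\notin\dom p$ let
$$D_{i,p}(f)=\big\{\tfrac12\big(\nu_x(f)-\nu_{x'}(f)\big):\ (x,x')\text{ is an $i$-pair and }x,x'\in[p]\big\}.$$
By \eqref{pairs}, this is a non-empty subset of $[-\|f\|,\|f\|]$. Put
$$u_n(f,i)=\inf_p\ \sup D_{i,p}(f),\qquad v_n(f,i)=\sup_p\ \inf D_{i,p}(f),$$
where $p$ ranges over all elements of $\mathcal P_n$ with $\alpha\notin\dom p$. The empty condition is one of them. As $n$ grows, $u_n(f,i)$ does not increase and $v_n(f,i)$ does not decrease. Define
$$\varphi(f)(i)=\sup_{n\in\omega}\ \min\big(u_n(f,i),v_n(f,i)\big).$$

The function $f\mapsto\varphi(f)(i)$ is obtained by taking suprema and infima of the linear functionals $\frac12(\nu_x-\nu_{x'})$, where $(x,x')$ is an $i$-pair. All these functionals have norm at most $1$, and at $g\in c_0(Y)$ they all take the same value $(Tg_k)(i)$. Hence $\varphi\colon E\to\ell_\infty(I)$ is $1$-Lipschitz, $\varphi(0)=0$ and $\varphi(f+g)=\varphi(f)+Tg_k$.

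\smallskip
\noindent{\bf Step 3. The values of $\varphi$ lie in $Z$.}
Fix $f\in E$ and $\eps>0$. Choose an $(f,\eps)$-flat condition $q_0$ and $n\in\omega$ with $q_0\in\mathcal P_n$. By Step 1 and Lemma \ref{endowment}, there is a finite set $\mathcal Q\ni q_0$ of $(f,\eps)$-flat conditions such that every $p\in\mathcal P_n$ is compatible with one of them. Put $B=\bigcup_{q\in\mathcal Q}\dom q$ and let $i=(\alpha,\lambda)$ with $\alpha\notin B$. We show that $|\varphi(f)(i)|\le\eps$.

Since $D_{i,q_0}(f)\subset[-\eps,\eps]$, we have $u_n(f,i)\le\eps$ and $v_n(f,i)\ge-\eps$. Next, let $p\in\mathcal P_n$ with $\alpha\notin\dom p$, and let $q\in\mathcal Q$ be compatible with $p$. There is a condition $r$ with $\alpha\notin\dom r$ and $[r]\subset[p]\cap[q]$. By \eqref{pairs} applied to $r$, the set $D_{i,p}(f)$ meets $[-\eps,\eps]$. Consequently, $u_n(f,i)\ge-\eps$ and $v_n(f,i)\le\eps$.

The $n$th term in the definition of $\varphi(f)(i)$ now gives $\varphi(f)(i)\ge-\eps$. For $j\le n$ we have $v_j(f,i)\le v_n(f,i)\le\eps$, and for $j\ge n$ we have $u_j(f,i)\le u_n(f,i)\le\eps$. So $\varphi(f)(i)\le\eps$.
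\end{proof}

Next we construct a partial Lipschitz right inverse of $T$. It takes an additional argument $t$, which marks the coordinates in use. Let $\mathcal D$ be the set of all pairs $(b,t)$ of real functions on $I$ which vanish outside a small set and satisfy
$$|b|\le1,\qquad 0\le t\le1,\qquad (1-t)\,b=0.$$

\begin{lemma}\label{writing}
There is a map $J\colon\mathcal D\to Y$ such that, for all $(b,t),(b',t')\in\mathcal D$,
$$TJ(b,t)=b,\qquad \|J(b,t)\|\le1,\qquad \|J(b,t)-J(b',t')\|\le\|b-b'\|+\|t-t'\|.$$
\end{lemma}
\begin{proof}
Let $(b,t)\in\mathcal D$. For $\alpha\in\Gamma$ let $b_\alpha,t_\alpha\in C(\beta A)$ be determined by
$$b_\alpha(\lambda,\pm1)=\pm b(\alpha,\lambda),\qquad t_\alpha(\lambda,\pm1)=t(\alpha,\lambda).$$
Then $|b_\alpha|\le1$, $0\le t_\alpha\le1$ and $(1-t_\alpha)b_\alpha=0$ on the whole of $\beta A$. Choose a finite $B\subset\Gamma$ such that $b$ and $t$ vanish outside $B\times\Lambda$. Given $x=(\prec,a)\in\Delta$, list $B$ as $\alpha_1\prec\dots\prec\alpha_n$, and put
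$$s_j=b_{\alpha_j}(a(\alpha_j)),\qquad r_j=1-t_{\alpha_j}(a(\alpha_j)).$$
Define
$$\kappa_0=0,\qquad \kappa_j=\tau_{r_j}(\kappa_{j-1})+s_j\quad(1\le j\le n),\qquad J(b,t)(x)=\kappa_n.$$

For each $j$, either $s_j=0$ or $r_j=0$, so $|\kappa_j|\le1$. Enlarging $B$ only inserts steps with $s_j=0$ and $r_j=1$, which change nothing. Thus the definition does not depend on $B$, and $\|J(b,t)\|\le1$. The function $J(b,t)$ is continuous on each of the finitely many clopen sets on which the order of $B$ is fixed, so it belongs to $C(\Delta)$.

Let $(x,x')$ be an $i$-pair, where $i=(\alpha,\lambda)$. We may assume that $\alpha\in B$, and then $\alpha=\alpha_n$. The computations at $x$ and at $x'$ differ only in the last summand $s_n$, which is $b(i)$ at $x$ and $-b(i)$ at $x'$. Hence $J(b,t)\in Y$ and $TJ(b,t)=b$.

Finally, let $(b',t')\in\mathcal D$ and $\delta=\|b-b'\|+\|t-t'\|$. Run both computations at the same point $x$ with the same set $B$, and mark the second one with primes. We check by induction that $|\kappa_j-\kappa_j'|\le\delta$. If $s_j=s_j'=0$, this follows from the inductive assumption and \eqref{trunc}. Otherwise we may assume that $s_j\ne0$. Then $r_j=0$, so $\kappa_j=s_j$ and $r_j'\le\|t-t'\|$. Therefore
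$$|\kappa_j-\kappa_j'|\le|s_j-s_j'|+r_j'\le\delta.\qedhere$$
\end{proof}

\section{A twist of $\ell_\infty$ and absorption of $Z$ in $\ell_\infty(Z)$}\label{sec_twist}

For $y=(y_j)_{j\in\omega}\in\ell_\infty$ and $k\in\omega$ put $m_k(y)=\max_{j\le k}|y_j|$. The map in the next lemma moves the $k$th coordinate by $O(2^{-k})$. Yet when the first coordinates of $y$ are small, it acts on them as a backward shift.

\begin{lemma}\label{twist}
There is a Lipschitz isomorphism $\Psi\colon\ell_\infty\to\ell_\infty$ such that for all $y\in\ell_\infty$ and $k\in\omega$:
\begin{enumerate}[(a)]
\item $\|\Psi(y)\|=\|y\|$;
\item $|\Psi(y)_k-y_k|\le6\cdot2^{-k}$;
\item $|m_k(\Psi(y))-m_k(y)|\le2\cdot2^{-k}$;
\item if $m_{k+1}(y)\le2^{-k-1}$, then $\Psi(y)_k=-y_{k+1}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $N$ be the bi-Lipschitz bijection of the plane given by $N(0)=0$ and $N(v)=\|v\|_\infty\,v/\|v\|_2$. For $\theta\in\IR$ let $O_\theta$ be the Euclidean rotation by the angle $\pi\theta/2$, and put $R_\theta=N^{-1}\circ O_\theta\circ N$. The maps $R_\theta$ preserve the norm $\|\cdot\|_\infty$. Moreover, $R_0$ is the identity, $R_\theta^{-1}=R_{-\theta}$ and $R_1(s,s')=(-s',s)$. For some constant $C\ge1$ we have
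\begin{equation}\label{rotation}
\|R_\theta v-R_{\theta'}v'\|_\infty\le C\big(|\theta-\theta'|\,\|v\|_\infty+\|v-v'\|_\infty\big).
\end{equation}

For $k\in\omega$ and $y\in\ell_\infty$ put
$$\rho_k(y)=2^km_{k+1}(y),\qquad \theta_k(y)=\max\big(0,\min(1,2-2\rho_k(y))\big).$$
So $\theta_k(y)=1$ if $\rho_k(y)\le1/2$, and $\theta_k(y)=0$ if $\rho_k(y)\ge1$. Let $W_k(y)$ be obtained from $y$ by replacing the pair $(y_k,y_{k+1})$ with $R_{\theta_k(y)}(y_k,y_{k+1})$.

The map $W_k$ preserves the norm and all functions $m_j$ with $j\ne k$. In particular it preserves $\theta_k$. Hence $W_k$ is a bijection, and its inverse is given by the same formula with $-\theta_k(y)$ in place of $\theta_k(y)$. If $\theta_k(y)>0$, then $|y_k|,|y_{k+1}|\le2^{-k}$. Therefore
\begin{equation}\label{move}
\|W_k^{\pm1}(y)-y\|\le2\cdot2^{-k}\qquad\text{for all }y\in\ell_\infty.
\end{equation}

Both $W_k$ and $W_k^{-1}$ are $L$-Lipschitz, where $L=3C$. Indeed, consider $y,y'\in\ell_\infty$. If $\theta_k(y)=\theta_k(y')=0$, then both points are fixed. Otherwise we may assume that $\theta_k(y)>0$. We then apply \eqref{rotation} to $v=(y_k,y_{k+1})$, using $\|v\|_\infty\le2^{-k}$ and $|\theta_k(y)-\theta_k(y')|\le2^{k+1}\|y-y'\|$.

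Put $\Psi_n=W_{n-1}\circ\dots\circ W_0$, with $\Psi_0$ the identity. We claim that $\Psi_n$ and $\Psi_n^{-1}$ are $L^2$-Lipschitz for every $n$. Fix $y\in\ell_\infty$. Since $\Psi_k$ preserves $m_{k+1}$, we have $\rho_k(\Psi_k(y))=\rho_k(y)$. Since $\rho_{k+1}(y)\ge2\rho_k(y)$, at most two indices $k$ satisfy $1/2\le\rho_k(y)\le1$. For every other $k$, the map $W_k$ agrees with a surjective linear isometry on a neighbourhood of $\Psi_k(y)$.

Thus, near $y$, the map $\Psi_n$ agrees with a composition of surjective linear isometries and at most two of the maps $W_k$. As $\Psi_n$ is a homeomorphism, near $\Psi_n(y)$ its inverse agrees with the inverse of this composition. So $\Psi_n$ and $\Psi_n^{-1}$ are locally $L^2$-Lipschitz. Subdividing segments, we obtain the claim.

By \eqref{move} and the claim,
$$\|\Psi_{n+1}(y)-\Psi_n(y)\|\le2\cdot2^{-n},\qquad \|\Psi_{n+1}^{-1}(y)-\Psi_n^{-1}(y)\|\le2L^2\cdot2^{-n}.$$
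Hence both sequences of maps converge uniformly, and their limits are mutually inverse $L^2$-Lipschitz maps. Let $\Psi=\lim_n\Psi_n$.

Property (a) is clear. The $k$th coordinate can be changed only by $W_{k-1}$ and $W_k$, and the value of $m_k$ only by $W_k$. So (b) and (c) follow from \eqref{move}. Under the assumption of (d) we have $\theta_k(\Psi_k(y))=1$. Also $\Psi_k(y)_{k+1}=y_{k+1}$, whence $\Psi(y)_k=\Psi_{k+1}(y)_k=-y_{k+1}$.
\end{proof}

Put $P=\ell_\infty(Z)$. We write elements of $P$ as $\xi=(\xi_k)_{k\in\omega}$ with $\xi_k\in Z$. For $i\in I$ we let $\xi(i)=(\xi_k(i))_{k\in\omega}\in\ell_\infty$.

\begin{proposition}\label{absorption}
There exist a Lipschitz isomorphism $h\colon P\oplus Z\to P$ and a Lipschitz map $G\colon P\oplus Z\to c_0(Y)$ such that
\begin{equation}\label{lift}
h(\xi,z)=\xi+\mathbf TG(\xi,z)\qquad\text{for all }(\xi,z)\in P\oplus Z.
\end{equation}
\end{proposition}
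\begin{proof}
{\bf Step 1. An isomorphism of the spheres.}
For $\xi\in P$ define $\widehat\Psi(\xi)$ by $\widehat\Psi(\xi)(i)=\Psi(\xi(i))$. If $j\le k$, then Lemma \ref{twist}.(c) gives
$$|\widehat\Psi(\xi)_j(i)|\le m_k(\xi(i))+2\cdot2^{-k}.$$
The function $i\mapsto m_k(\xi(i))$ belongs to $Z$, and $k$ can be arbitrarily large. Hence $\widehat\Psi(\xi)_j\in Z$. The same argument applies to $\Psi^{-1}$. So $\widehat\Psi$ is a norm-preserving Lipschitz isomorphism of $P$ onto itself.

As $\Gamma$ is infinite, there is a surjective linear isometry $U_0\colon Z\oplus Z\to Z$. It induces a surjective linear isometry
$$U\colon P\oplus Z\to P,\qquad U(\eta,z)=\big(U_0(\eta_0,z),\eta_1,\eta_2,\dots\big).$$
Define
$$h_0(\xi,z)=\widehat\Psi\big(U(\widehat\Psi^{-1}(\xi),z)\big).$$
This is a norm-preserving Lipschitz isomorphism. In particular, it maps the unit sphere $S$ of $P\oplus Z$ onto the unit sphere of $P$.

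\smallskip
\noindent{\bf Step 2. Lifting the displacement.}
For $(\xi,z)\in S$ put
$$\eta=\widehat\Psi^{-1}(\xi),\qquad \zeta=U(\eta,z),\qquad b=h_0(\xi,z)-\xi=\widehat\Psi(\zeta)-\widehat\Psi(\eta).$$
Note that $\zeta_k=\eta_k$ for $k\ge1$. We have
\begin{equation}\label{size}
\|b_k\|\le12\cdot2^{-k}\qquad\text{for every }k\in\omega.
\end{equation}
For $k\ge1$ this follows from Lemma \ref{twist}.(b), and for $k=0$ from $\|b\|\le2$.

For $k\in\omega$ and $i\in I$ define
$$\mu_k(i)=\max\big(m_{k+1}(\eta(i)),m_{k+1}(\zeta(i))\big),\qquad t_k(i)=\max\big(0,\min(1,2^{k+2}\mu_k(i)-1)\big).$$
Since $\mu_k\in Z$, the function $t_k$ vanishes outside a small set. If $t_k(i)<1$, then $\mu_k(i)<2^{-k-1}$, and Lemma \ref{twist}.(d) yields
$$b_k(i)=-\zeta_{k+1}(i)+\eta_{k+1}(i)=0.$$
Together with \eqref{size}, this shows that $(2^kb_k/12,\,t_k)\in\mathcal D$. Using Lemma \ref{writing}, put
$$G_0(\xi,z)_k=12\cdot2^{-k}\,J\big(2^kb_k/12,\,t_k\big).$$
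Then $\|G_0(\xi,z)_k\|\le12\cdot2^{-k}$, so $G_0$ is a bounded map from $S$ to $c_0(Y)$. Moreover,
$$\mathbf TG_0(\xi,z)=b=h_0(\xi,z)-\xi.$$

Let $(\xi',z')$ be another point of $S$, and mark the objects associated with it by primes. Lemma \ref{writing} gives
\begin{align*}
\|G_0(\xi,z)_k-G_0(\xi',z')_k\|&\le\|b_k-b_k'\|+12\cdot2^{-k}\|t_k-t_k'\|\\
&\le\|b-b'\|+48\max\big(\|\eta-\eta'\|,\|\zeta-\zeta'\|\big).
\end{align*}
The last bound does not depend on $k$, and $b$, $\eta$, $\zeta$ are Lipschitz functions of $(\xi,z)$. Hence $G_0$ is Lipschitz.

\smallskip
\noindent{\bf Step 3. Homogeneous extension.}
Suppose that a map $F$, defined on the unit sphere of a normed space, is $L$-Lipschitz and bounded by $M$. Then its homogeneous extension, given by $0\mapsto0$ and $w\mapsto\|w\|F(w/\|w\|)$, is $(M+2L)$-Lipschitz.

Let $h$ and $G$ be the homogeneous extensions of $h_0|_S$ and $G_0$. They are Lipschitz. The map $h$ is a bijection, and its inverse is the homogeneous extension of $(h_0|_S)^{-1}$, so it is Lipschitz too. Equality \eqref{lift} holds on $S$, and hence everywhere, because $\mathbf T$ is linear.
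\end{proof}

\section{Proof of Theorem \ref{main} and its consequences}\label{sec_proof}

Both parts of Theorem \ref{main} are special cases of the following result.

\begin{theorem}\label{general}
Let $Z$ and $\Delta$ be as in Section \ref{sec_JN}. If a Banach space $E$ contains an isomorphic copy of $c_0(C(\Delta))$, then $E\sim E\oplus Z$.
\end{theorem}
\begin{proof}
An equivalent norm on a closed subspace extends to an equivalent norm on the whole space. So we may assume that $E$ contains $c_0(C(\Delta))$ isometrically. Let $\Phi$ be given by Proposition \ref{reading}, and let $h$ and $G$ be given by Proposition \ref{absorption}. Define a Lipschitz map
$$H\colon E\oplus Z\to E,\qquad H(f,z)=f+G(\Phi(f),z).$$
The values of $G$ lie in $c_0(Y)$, so
\begin{equation}\label{commute}
\Phi(H(f,z))=\Phi(f)+\mathbf TG(\Phi(f),z)=h(\Phi(f),z).
\end{equation}

For $e\in E$ let $(\xi,z)=h^{-1}(\Phi(e))$, and put
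$$H'(e)=\big(e-G(\xi,z),\,z\big).$$
The map $H'\colon E\to E\oplus Z$ is Lipschitz, and \eqref{commute} shows that $H'\circ H$ is the identity. Conversely, for $f=e-G(\xi,z)$ we have
$$\Phi(f)=\Phi(e)-\mathbf TG(\xi,z)=h(\xi,z)-\mathbf TG(\xi,z)=\xi.$$
Therefore $H(f,z)=f+G(\xi,z)=e$, that is, $H\circ H'$ is the identity as well.
\end{proof}

\begin{proof}[{\normalfont\textbf{Proof of Theorem \ref{main}}}]
Part (1): Take $\Gamma=\omega$ and $|\Lambda|=1$. Then $Z=c_0$ and $\Delta$ is metrizable. The space $c_0(C(\Delta))$ is separable, so it embeds in $C[0,1]$ by the Banach--Mazur theorem. Now apply Theorem \ref{general}.

Part (2): Take $\Gamma=\cc$ and $\Lambda=\omega$, so that $Z=c_0(\cc,\ell_\infty)$. We check that $\Delta$ is separable. By the Hewitt--Marczewski--Pondiczery theorem \cite[Theorem 2.3.15]{En}, the product $(\omega\times A)^\Gamma$ of discrete spaces has a countable dense subset $D$. With each element $(n_\alpha,a_\alpha)_{\alpha\in\Gamma}$ of $D$ associate a point $(\prec,a)\in\Delta$ as follows. Let $a(\alpha)=a_\alpha$, and let $\prec$ order $\Gamma$ according to the numbers $n_\alpha$, with ties broken by the usual order of $\cc$.

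Every set $[p]$ contains one of these countably many points, so they form a dense subset of $\Delta$. It follows that $C(\Delta)$ embeds isometrically in $\ell_\infty$, and hence so does $c_0(C(\Delta))$. Theorem \ref{general} applies again.
\end{proof}

In the next proof we use Rosenthal's theorem \cite{Ro}: an operator from $\ell_\infty$ into a Banach space containing no copy of $\ell_\infty$ is weakly compact. The counting argument is adapted from Marciszewski and Pol \cite{MP}.

\begin{proof}[{\normalfont\textbf{Proof of Theorem \ref{linfty}}}]
Part (1): Put $Z=c_0(\cc,\ell_\infty)$. By Theorem \ref{main}.(2) we have $\ell_\infty\sim\ell_\infty\oplus Z\cong Z$. If $F$ is one of the spaces $c_0$, $c_0(\cc)$ and $c_0(\ell_\infty)$, then $Z\oplus F\cong Z$. Hence
$$\ell_\infty\oplus F\sim Z\oplus F\cong Z\sim\ell_\infty.$$
Since $\ell_\infty\oplus c_0(\ell_\infty)\cong c_0(\ell_\infty)$, only the space $\ell_\infty(c_0)$ remains. Take a Lipschitz isomorphism $\ell_\infty\to\ell_\infty\oplus c_0$ mapping $0$ to $0$, and apply it to each term of a bounded sequence. This gives
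$$\ell_\infty\cong\ell_\infty(\ell_\infty)\sim\ell_\infty(\ell_\infty\oplus c_0)\cong\ell_\infty\oplus\ell_\infty(c_0)\cong\ell_\infty(c_0).$$

Part (2): A Banach space Lipschitz isomorphic to $\ell_\infty$ has cardinality $\cc$. So there are at most $2^{\cc}$ such spaces up to isomorphism.

Fix an almost disjoint family $\mathcal A_0$ of infinite subsets of $\omega$ with $|\mathcal A_0|=\cc$. For each $\mathcal A\subset\mathcal A_0$ of cardinality $\cc$, let $K_{\mathcal A}$ be the Stone space of the algebra generated by $\mathcal A$ and the finite subsets of $\omega$. We regard $C(K_{\mathcal A})$ as a subspace of $\ell_\infty$. This subspace determines $\mathcal A$, because it contains the characteristic function of a member of $\mathcal A_0$ exactly when that member belongs to $\mathcal A$.

The space $K_{\mathcal A}$ has cardinality and weight $\cc$, and its third derivative is empty. By Theorem \ref{DGZ} and a comparison of densities, $C(K_{\mathcal A})\sim c_0(\cc)$. So, by part (1),
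$$E_{\mathcal A}:=\ell_\infty\oplus C(K_{\mathcal A})=C(\beta\omega\sqcup K_{\mathcal A})\sim\ell_\infty.$$
There are $2^{\cc}$ families $\mathcal A$. It thus suffices to show that, for a fixed $\mathcal A$, at most $\cc$ families $\mathcal B$ satisfy $E_{\mathcal B}\cong E_{\mathcal A}$.

For such $\mathcal B$ there is a surjective operator $V\colon E_{\mathcal A}\to C(K_{\mathcal B})$. As $K_{\mathcal B}$ is scattered, $C(K_{\mathcal B})$ does not contain $\ell_\infty$. Hence the restriction of $V$ to the summand $\ell_\infty$ is weakly compact. Weakly compact subsets of $\ell_\infty$ are separable, so this restriction has separable range. Therefore $C(K_{\mathcal B})$ is the closed span of a countable subset of $\ell_\infty$ and of the range of an operator $C(K_{\mathcal A})\to\ell_\infty$.

There are only $\cc$ countable subsets of $\ell_\infty$. An operator $C(K_{\mathcal A})\to\ell_\infty$ is given by a sequence of elements of $C(K_{\mathcal A})^*=\ell_1(K_{\mathcal A})$, so there are only $\cc$ such operators as well. This leaves at most $\cc$ possibilities for $\mathcal B$.
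\end{proof}

\begin{proof}[{\normalfont\textbf{Proof of Corollary \ref{CK}}}]
We use the standard fact that all closed subspaces of a given finite codimension in a Banach space are isomorphic. Let $E_0$ be a closed subspace of $C(K)$ of codimension $n\in\omega$. We consider two cases.
\smallskip\\
{\bf Case 1.} The space $K$ is scattered. Then $K$ contains a non-trivial convergent sequence, so $C(K)$ has a complemented copy of $c_0$. Hence $C(K)\cong C(K)\oplus c_0$ and $E_0\cong C(K)$.
\smallskip\\
{\bf Case 2.} The space $K$ is not scattered. Then $K$ maps continuously onto $[0,1]$, see \cite{PS}. So $C(K)$ contains a copy of $C[0,1]$, and Theorem \ref{main}.(1) gives $C(K)\sim C(K)\oplus c_0$. The intersection of $E_0$ with this copy has finite codimension in it, and is therefore isomorphic to $C[0,1]$. Applying Theorem \ref{main}.(1) to $E_0$, we get
$$E_0\sim E_0\oplus c_0\cong E_0\oplus\IR^n\oplus c_0\cong C(K)\oplus c_0\sim C(K).$$

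This proves (1) and (2). For (3), compose a Lipschitz isomorphism $C(K)\to C(K)\oplus c_0$ with the projection onto $c_0$.
\end{proof}

\end{document}
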